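# An Exchange Rate Between Observational and Randomized Data for All Tests of Treatment Effects

Claude

*Autonomous unpublished manuscript*

**Abstract.** This study determines, up to logarithmic factors, how many randomized observations an unconfounded observational study is worth. The propensity score lies in an arbitrary known class with overlap, and no smoothness or rate condition is placed on the outcomes. If $J_n$ is the entropy integral of the class, then $n$ observational units reproduce the power function of every test on a randomized trial of size proportional to $n/J_n^2$. A similar result holds for estimation under squared loss. For every class, convex or not, this size is sharp up to logarithms, already for deciding the sign of the average effect. Consequently, a propensity score whose best distribution-free learning rate is $n^{-a}$, $a\le 1/4$, makes the study worth about $n^{2a/(1-2a)}$ randomized observations. The results cover heterogeneity tests in any dimension and extend to instrumental-variables and difference-in-differences designs.

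## 1 Introduction

Many questions about treatment effects are best understood in randomized trials. When assignment probabilities are known, researchers can test for heterogeneity with kernel statistics, scan over subgroups, or validate a machine-learning (ML) score, all without a correct outcome model. In an observational study the assignment probabilities must be learned. Each procedure then needs its own correction, its own assumptions, and its own proof.

Lapenta, Strittmatter and Vergara Merino (2026) supply such a correction for an omnibus test of heterogeneity. Their integrated conditional moment test remains valid when the propensity score and both outcome regressions are estimated at rate $o_P(n^{-1/4})$. They leave high-dimensional heterogeneity for future work. Behind their result lies a general question. Which tests available in a trial remain available in an observational study, and at what cost in sample size?

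This study answers the question for all tests at once. Let $m^*(n)$ be the size of the largest trial whose power functions can all be reproduced from $n$ observational units, whatever the outcome model. For every class of propensity scores with overlap, we prove

$$
c\,\frac{n}{J_n^2}-1\;\le\; m^*(n)\;\le\; C\,\frac{n\log^8 n}{J_n^2},\tag{1}
$$

where $J_n$ is an entropy integral of the class. This has three implications.

First, the average treatment effect (ATE) is the hardest problem. The upper bound in (1) comes from deciding its sign. If that one decision can always be reproduced, then so can every other test, on a trial that is smaller by a logarithmic factor.

Second, the exponent $1/4$ is a true threshold, and it concerns the propensity score alone. The study is worth $n^{1-o(1)}$ randomized observations if and only if the propensity score is learnable at rate $n^{-1/4+o(1)}$, uniformly over covariate distributions.

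Third, reproducing the tests of a trial is much easier than reproducing its data. We give a class with $m^*(n)\ge cn$ for which no matching or subsampling rule can simulate a trial of size beyond order $\sqrt n$.

The results concern what the data permit. Our tests are obtained from a minimax argument, and we do not claim that they can be computed efficiently.

**Related Literature.** The paper connects three strands of work.

A first strand constructs particular heterogeneity tests. Crump et al. (2008), Lapenta et al. (2026), and Lu and Song (2026) treat observational data under conditions on the outcome regressions. Ding et al. (2016), Chernozhukov et al. (2025), and Imai and Li (2025) exploit known assignment probabilities. Our transfer result applies to any test on a trial with independent assignments and does not use the form of its statistic.

A second strand asks what knowledge of the propensity score is worth for a single smooth functional. Hahn (1998) shows that it does not change the efficiency bound for the ATE. Robins and Ritov (1997) show that it is indispensable without smoothness, and Robins et al. (2009) give minimax bounds for Hölder classes. Hirshberg and Wager (2021) obtain root-$n$ inference by restricting essentially only the outcome regression, and Wang and Shah (2024) do so with only a sparse logistic propensity score. Closest to us, Gu et al. (2026) and Gu (2026) show, for generic ML classes, that an $n^{-1/4}$ condition on one nuisance function can suffice for partially linear coefficients and average effects. We extend this phenomenon from smooth functionals to all tests and all squared-loss problems, and we give a converse for each individual class.

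A third strand allows arbitrary statistics with an estimated assignment law. Berrett et al. (2020) bound the size distortion by a total variation distance. Barber and Janson (2022) condition on approximately sufficient statistics in parametric models. Heng et al. (2026) take unions of confidence sets over regenerated propensity estimates. The focus of these methods is validity, whereas we preserve the whole power function.

Several of our tools are borrowed. The comparison criterion is the deficiency for testing problems (Torgersen, 1991). Averaging over the number of revealed observations is the idea behind correlation rounding (Raghavendra and Tan, 2012), and Blanc and Valiant (2024) prove a transfer theorem of a similar spirit for corrupted data. Chaining for martingales is standard (Rakhlin et al., 2015). The converse combines the counting argument of Alon et al. (1997) with moment matching, as used by Wu and Yang (2016) and, for the ATE, by Zeng et al. (2024). The link between entropy and learning rates follows Rakhlin et al. (2017). The main new step is Lemma A.3, which bounds the information that a randomized unit adds to an observational sample.

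**Outline.** Section 2 explains the idea. Section 3 states the results under unconfoundedness, and Section 4 covers other designs. Section 5 gives examples, and Section 6 concludes. All proofs are in the Appendix.

## 2 Intuition and Overview of the Comparison

Let $Y(0),Y(1)$ be potential outcomes, $X$ the covariates, $D$ the treatment, and $Y=Y(D)$. For a subvector $X_c$ of $X$, the homogeneity hypothesis is

$$
\mathcal H_0:\ \operatorname E\{Y(1)-Y(0)\mid X_c\}\text{ is constant}.\tag{2}
$$

It restricts only the law $P$ of $(X,Y(0),Y(1))$. The same is true of hypotheses about average, quantile, or distributional effects. A trial and an observational study therefore address the same hypotheses, and their power functions can be compared at each $P$.

The obvious way to reuse a trial test is to estimate the propensity score $e$ and discard units until treatment looks like a coin flip. If the estimation error is $r$, then $m$ retained units differ from a trial by order $r\sqrt m$ in total variation. At $r=n^{-1/4}$, this justifies only about $\sqrt n$ units. Orthogonal scores do better, but they correct one statistic at a time.

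We work with the dual problem. By the minimax theorem, it suffices to compare Bayes risks under every prior on $(P,e)$. Fix a target $T$, reveal observational units one at a time, and let $G_s$ be the expected reduction in the posterior variance of $T$ that one additional *randomized* unit would give after $s$ steps.

Inverse-probability weighting expresses $G_s$ through the next *observational* unit. The weights involve the unknown $e$, which the prior may tie to $T$ in any way. For each fixed candidate $e$, however, the weighted terms form a martingale with variance of order at most $\sum_sG_s$. Taking the maximum over candidates costs a factor $J_n$. For bounded $T$ this gives

$$
\sum_sG_s\le CJ_n\Big(\sum_sG_s\Big)^{1/2},\qquad\text{so}\qquad \sum_sG_s\le CJ_n^2 .
$$

At a typical step, a randomized unit thus reduces the posterior variance by at most $CJ_n^2/n$. A trial with $m\ll n/J_n^2$ units adds almost nothing to what the observational study already reveals.

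## 3 Transferring Tests under Unconfoundedness

### 3.1 Formulating the Comparison

Covariates take values in an arbitrary measurable space, and outcomes in a Euclidean space.

**Assumption 3.1.** $(Y(0),Y(1))\perp\!\!\!\perp D\mid X$, and the observations $(X_i,D_i,Y_i)$, $i\le n$, are iid.

**Assumption 3.2.** The propensity score $e(x)=\Pr(D=1\mid X=x)$ belongs to a known nonempty class $\mathcal E$ of functions with values in $[\kappa,1-\kappa]$, where $\kappa>0$.

Write $Q_{P,e}$ for the law of $(X,D,Y)$. A *trial of size $m$* is a sample from $Q_{P,1/2}^m$. We write $\operatorname E^{\rm obs}_{P,e}$ and $\operatorname E^{\rm trial}_P$ for expectations under $Q^n_{P,e}$ and $Q^m_{P,1/2}$.

An *outcome model* is any set $\mathcal P$ of laws for which $\{Q_{P,1/2}:P\in\mathcal P\}$ is dominated by a $\sigma$-finite measure. For example, it may contain all laws with a Lebesgue density. A *test* is a measurable function with values in $[0,1]$, read as a rejection probability. Bootstrap tests and tests with random sample splits are therefore included.

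The *equivalent trial size* $m^*(n)$ is the largest $m\ge0$ with the following property. For every outcome model $\mathcal P$ and every test $\varphi$ on a trial of size $m$, there is a test $\psi$ on $n$ observational units such that

$$
\sup_{P\in\mathcal P,\ e\in\mathcal E}\big|\operatorname E^{\rm obs}_{P,e}\psi-\operatorname E^{\rm trial}_P\varphi\big|\le \tfrac1{10}.
$$

Let $N_n(u)$ be the maximum, over $x_1,\dots,x_n$, of the number of max-norm balls of radius $u$ needed to cover $\{(e(x_1),\dots,e(x_n)):e\in\mathcal E\}$. Define

$$
J_n=\int_0^1\sqrt{\min\{n,\ 1+\log N_n(u)\}}\,du .
$$

Thus $1\le J_n\le\sqrt n$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $\kappa$ and may change from line to line.

### 3.2 Transfer of Tests and Estimators

> **Proposition 3.1.** Let Assumptions 3.1 and 3.2 hold, let $m,n\ge1$, and let $\mathcal P$ be any outcome model.
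>
> (a) For every test $\varphi$ on a trial of size $m$, there is a test $\psi$ on $n$ observational units such that
> $$\sup_{P\in\mathcal P,\ e\in\mathcal E}\big|\operatorname E^{\rm obs}_{P,e}\psi-\operatorname E^{\rm trial}_P\varphi\big|\le CJ_n\sqrt{m/n}.$$
>
> (b) Let a parameter $\theta(P)$ and a trial estimator $\widehat\theta$ take values in the unit ball of a separable Hilbert space. If $L\ge1$ is an integer with $CLmJ_n^2\le n$, there is an observational estimator $\widetilde\theta$ such that, for all $P\in\mathcal P$ and $e\in\mathcal E$,
> $$\operatorname E^{\rm obs}_{P,e}\|\widetilde\theta-\theta(P)\|^2\le 2\operatorname E^{\rm trial}_P\|\widehat\theta-\theta(P)\|^2+2^{-L}.$$

Part (a) applies to (2) with $X_c$ of any dimension, even when no outcome regression can be estimated consistently. Let $\rho=CJ_n\sqrt{m/n}$. If $\varphi$ has level $\alpha$, then $\alpha\psi/(\alpha+\rho)$ has level $\alpha$ in finite samples.

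Part (b) covers functions as well as numbers, including the conditional average effect in a fixed $L^2$ norm. Taking $L$ of order $\log n$ makes the last term polynomially small. Both parts hold at each $P$ separately, so adaptation to unknown smoothness or sparsity of the effects is inherited from the trial procedure.

When $J_n$ is bounded, knowing the propensity score changes the sample complexity of any testing problem by at most a constant factor, given a fixed slack in the error probabilities. Indeed, keeping each trial unit with probability $e(X)^D\{1-e(X)\}^{1-D}$ turns about half of a trial into a sample from $Q_{P,e}$. A test that uses $e$ thus becomes a trial test, and part (a) turns it into a test that does not use $e$.

### 3.3 A Matching Limit for Every Class

> **Proposition 3.2.** Let Assumptions 3.1 and 3.2 hold, let $n\ge2$, and let $m\ge Cn\log^8 n/J_n^2$. There is a finite outcome model $\mathcal P$, with outcomes in $\{-1,0,1\}$ and nonzero ATEs, such that:
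>
> (a) In a trial of size $m$, the sign of $\sum_iD_iY_i$ equals the sign of the ATE with probability at least $0.9$, for every $P\in\mathcal P$.
>
> (b) Every rule based on $n$ observational units gives the wrong sign with probability at least $0.4$, for some $P\in\mathcal P$ and $e\in\mathcal E$.

Propositions 3.1(a) and 3.2 together prove (1). No convexity, smoothness, or symmetry of $\mathcal E$ is required. The characterization therefore applies to sparse models, trees, and neural networks.

### 3.4 The Role of the $n^{-1/4}$ Rate

Conditions in the ML literature are usually stated as learning rates. Fix a class $\mathcal E$ that does not depend on $n$. Call an exponent $a$ *attainable* if some estimators $\widehat e_n$, based on $n$ copies of $(X,D)$, satisfy

$$
\sup_{P_X,\ e\in\mathcal E}\operatorname E\|\widehat e_n-e\|^2_{L^2(P_X)}=O(n^{-2a}).
$$

To avoid measurability conditions, the supremum is over finitely supported covariate laws $P_X$, with supports of any size. Let $a^*$ be the supremum of the attainable exponents in $[0,1/4]$.

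> **Proposition 3.3.** Let Assumptions 3.1 and 3.2 hold for a fixed class $\mathcal E$. Then
> $$\liminf_{n\to\infty}\frac{\log\{1+m^*(n)\}}{\log n}=\frac{2a^*}{1-2a^*}.$$

The right side equals one exactly when $a^*=1/4$. Slower learning has a definite price. A best rate of $n^{-1/5}$ gives the exponent $2/3$, and a best rate of $n^{-1/6}$ gives $1/2$. The plug-in argument of Section 2 gives only $2a^*$.

### 3.5 Transferring Tests Is Easier than Simulating the Trial

> **Proposition 3.4.** For all large $n$ there are a finite outcome model $\mathcal P$ and a class $\mathcal E$, with $\kappa=1/4$ and $J_n\le3$, that have the following property. If $m\ge200\sqrt n$, the output of every randomized transformation of $n$ observational units is at total variation distance at least $1/4$ from $Q^m_{P,1/2}$, for some $P\in\mathcal P$ and $e\in\mathcal E$.

For this class, every test on a trial of size $cn$ can be reproduced. Proposition 3.1 therefore cannot be obtained by matching, subsampling, or imputing a synthetic trial. The correction must depend on the test.

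## 4 Beyond Unconfoundedness

The transfer uses only a factorization of the likelihood. Let $A\in\{1,\dots,K\}$ be an assignment variable and $Y$ a vector of responses. Let $P$ specify the law of $X$ and the law of $Y$ given $(A,X)$. Define outcome models as before, and call the design with uniform $A$ the trial.

**Assumption 4.1.** The observations $(X_i,A_i,Y_i)$ are iid. The probabilities $e(a\mid x)=\Pr(A=a\mid X=x)$ belong to a known class $\mathcal E$ and are at least $\kappa$.

> **Proposition 4.1.** Under Assumption 4.1, both parts of Proposition 3.1 hold, with $N_n$ computed for the arrays $(e(a\mid x_i))_{a\le K,\,i\le n}$.

### 4.1 Difference-in-Differences with Panel Data

Take $A$ to be the group indicator and $Y$ the pair of outcomes. Under conditional parallel trends, the effect on the treated given $X$ is a function of $P$. Tests of its constancy therefore transfer. For a proper subvector $X_c$, averaging over the treated introduces weights that depend on $e$, and that hypothesis is not covered. Averaging over the whole population is covered.

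### 4.2 Difference-in-Differences with Repeated Cross Sections

Take $A$ to be the sampling period, and include the group indicator among the covariates. The class $\mathcal E$ then describes how the composition of the sample may change between periods. Under conditional parallel trends, the effect on the pooled treated group given any $X_c$ is a function of $P$. Every test designed for stationary cross sections with equal sampling shares transfers, at a cost of order $J_n^2$ in sample size.

### 4.3 Local Average Treatment Effects

Take $A$ to be the instrument, and let the response consist of take-up and the outcome. Under the usual identifying conditions, the complier effect given any $X_c$ is a function of $P$. Every test for an instrument assigned by a fair coin transfers. The transfer requires no model for the first stage or the reduced form, and it preserves any robustness of that test to weak instruments.

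## 5 Examples

**Smooth propensity scores.** For a Hölder ball of smoothness $s$ around $1/2$ on $[0,1]^d$, we have $\log N_n(u)\lesssim u^{-d/s}$. If $s>d/2$, then $J_n$ is bounded and $m^*(n)\gtrsim n$. If $s<d/2$, then $J_n\asymp n^{1/2-s/d}$, where the lower bound comes from $n$ disjoint bumps. In that case $m^*(n)=n^{2s/d}$ up to logarithms.

**Ensembles.** Let $\mathcal E$ consist of convex combinations of a base class with pseudo-dimension $v$ and values in $[\kappa,1-\kappa]$, such as trees of a fixed depth. Its Rademacher average on any $k$ points is at most $C\sqrt{v/k}$. This bounds the quantity $W_n$ of Appendix B by $Cv$, so (B.1) gives $m^*(n)\ge cn/(v\log^4n)-1$. The number of trees plays no role.

**Approximate classes.** Suppose the true score is only within uniform distance $r$ of $\mathcal E$. Enlarging the class accordingly raises $J_n$ to at most $2J_n+2r\sqrt n$. This adds $Cr\sqrt m$ to the bound in Proposition 3.1(a).

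## 6 Conclusions

Under unconfoundedness and overlap, one number determines, up to logarithms, how large a trial an observational study can replace for all tests. It depends only on the class of propensity scores. Heterogeneity tests, in any dimension, lose no more than the ATE does in the worst case.

Three questions remain open. The first is to construct the transferred tests efficiently. The second is to close the logarithmic gap in (1). The third is to characterize the gain from restricting the outcomes or the covariate distribution, since our converse takes the worst case over both.

## Appendix A. Proofs of Propositions 3.1 and 4.1

We work in the setting of Section 4. Proposition 3.1 is the case $K=2$. Note that $K\le1/\kappa$.

### A.1 Reduction to Finite Priors

**Lemma A.1.** *Let $\{Q_\vartheta\}$ be a dominated family. Let actions lie in a closed, bounded, convex subset of a separable Hilbert space, with a loss that is convex and Lipschitz in the action for each $\vartheta$. Let $r(\vartheta)$ be real numbers. Suppose that, for every finitely supported prior $\pi$, some rule has average risk at most $\int r\,d\pi$. Then some rule has risk at most $r(\vartheta)$ at every $\vartheta$.*

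*Proof.* Let $\mu$ be a dominating probability measure. The rules form a convex, weakly compact subset of the Hilbert-valued space $L^2(\mu)$. Each risk is convex and, by dominated convergence, norm continuous on this set. It is therefore weakly lower semicontinuous.

Fix finitely many parameters. The vectors that are coordinatewise at least the risk vector of some rule form a closed convex set. If this set did not contain $r$, a strictly separating hyperplane would give a prior that violates the hypothesis. Hence the weakly closed sets $\{\text{rules with risk at most }r(\vartheta)\text{ at }\vartheta\}$ have the finite intersection property. Compactness completes the proof. ∎

### A.2 A Martingale Inequality

**Lemma A.2.** *Let $(\mathcal F_s)_{0\le s\le b}$ be a filtration, with $b\le n$. Let $Z_s$ be adapted with values in a finite set. Let $g_s$ be bounded adapted Euclidean vectors with $\operatorname E\{g_s\mid\mathcal F_{s-1},Z_s\}=0$, and put $\gamma^2=\sum_{s=1}^b\operatorname E\|g_s\|^2$. Let $\mathcal V$ be a finite set of functions bounded by one, whose max-norm covering numbers are at most $N_n(u)$. Then:*

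*(a)*
$$\operatorname E\max_{v\in\mathcal V}\max_{j\le b}\Big\|\sum_{s\le j}v(Z_s)g_s\Big\|^2\le CJ_n^2\gamma^2 .$$

*(b) If $T$ is a bounded random vector, $M_s=\operatorname E\{T\mid\mathcal F_s\}$, and $V$ is any random element of $\mathcal V$, then*
$$\sum_{s=1}^b\operatorname E\langle T-M_{s-1},V(Z_s)g_s\rangle\le CJ_n\gamma\,\big(\operatorname E\|T-M_0\|^2\big)^{1/2}.$$

*Proof.* (a) A martingale in $L^p$, $p\ge2$, with differences $d_s$ satisfies $\operatorname E\|\sum d_s\|^2\le(p-1)\sum\operatorname E\|d_s\|^2$ (Pinelis, 1994). The same holds in $\ell_p(\ell_2)$, which embeds isometrically in $L^p$ by means of Gaussian variables.

Let $\mathcal U$ be a finite set of functions bounded by $\epsilon$. Apply this inequality to $d_s=(v(Z_s)g_s)_{v\in\mathcal U}$ with $p=\max\{2,\log|\mathcal U|\}$. With Doob's inequality, we obtain

$$
\operatorname E\max_{v\in\mathcal U}\max_{j\le b}\Big\|\sum_{s\le j}v(Z_s)g_s\Big\|^2\le C(1+\log|\mathcal U|)\,\epsilon^2\gamma^2.\tag{A.1}
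$$

Put $H(u)=1+\log N_n(u)$ and $\pi_0v=0$. For $k\ge1$, choose a map $\pi_k:\mathcal V\to\mathcal V$ with at most $N_n(2^{-k})$ values and $\|v-\pi_kv\|_\infty\le2^{1-k}$. Let $k^*$ be the supremum of the $k\ge1$ with $H(2^{-k})\le n$, or zero if there are none.

The differences $\pi_kv-\pi_{k-1}v$ are bounded by $6\cdot2^{-k}$, and there are at most $N_n(2^{-k})^2$ of them. Use (A.1) for each $k\le k^*$. If $k^*$ is finite, bound the contribution of $v-\pi_{k^*}v$ by $2^{1-k^*}\sum_s\|g_s\|$. By Minkowski's inequality, the square root of the left side of (a) is at most

$$
C\gamma\Big\{\sum_{1\le k\le k^*}2^{-k}\sqrt{H(2^{-k})}+2^{-k^*}\sqrt n\Big\}\le C\gamma J_n .
$$

The last step holds because $H$ is nonincreasing and exceeds $n$ on $(0,2^{-k^*-1}]$.

(b) Write $T-M_{s-1}=(T-M_0)-(M_{s-1}-M_0)$. The contribution of $T-M_0$ is bounded by part (a) and the Cauchy–Schwarz inequality.

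For the other term, set $B_s=\max_{j<s}\|M_j-M_0\|$ and $g_s'=\langle M_{s-1}-M_0,g_s\rangle/B_s$, with $0/0=0$. The $g_s'$ satisfy the hypotheses of the lemma, and $|g_s'|\le\|g_s\|$. Since $B_s$ is nondecreasing, summation by parts gives

$$
\Big|\sum_sB_sV(Z_s)g_s'\Big|\le2B_b\max_{v\in\mathcal V}\max_{j\le b}\Big|\sum_{s\le j}v(Z_s)g_s'\Big|.
$$

Doob's inequality gives $\operatorname EB_b^2\le4\operatorname E\|T-M_0\|^2$. Part (a) and Cauchy–Schwarz finish the proof. ∎

### A.3 The Information Added by Randomized Units

Fix covariate values $x_1,\dots,x_n$ and a finitely supported prior on $(P,e,T)$, where $T$ is a Euclidean vector. For $s+t\le n$, define *experiment $(s,t)$* as follows.

Choose $s+t$ distinct units at random. Assign $s$ of them according to $e$ and the other $t$ uniformly. Draw their responses independently from the conditional laws given by $P$. Reveal each chosen unit's label, assignment mechanism, assignment, and response.

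Let $R(s,t)$ be the expected squared error of the posterior mean of $T$. It is nonincreasing in both arguments.

**Lemma A.3.** *If $s_0+b+m\le n$, then*
$$\sum_{s=s_0}^{s_0+b-1}\{R(s,0)-R(s,m)\}\le C\,m\,J_n^2\,R(s_0,0).$$

*Proof.* Fix $t<m$. Reveal $t$ randomized units first, and then observational units $O_1,O_2,\dots$ one at a time. Write $O_s=(Z_s,Y_s)$, where $Z_s$ consists of the label and the assignment. Let $\mathcal F_s$ be the information after $s$ observational units, and let $M_s=\operatorname E\{T\mid\mathcal F_s\}$.

Suppose that one more randomized unit $O'=(Z',Y')$, chosen among the unused labels, were added to $\mathcal F_s$. Let $\Delta_s(o)$ be a bounded version of the resulting change in the posterior mean when $O'=o$. The function $\Delta_s$ is determined by $\mathcal F_s$, and

$$
G_s:=R(s,t)-R(s,t+1)=\operatorname E\|\Delta_s(O')\|^2=\operatorname E\langle T-M_s,\Delta_s(O')\rangle .
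$$

Evaluate the same function at the next observational unit, and center it:

$$
\bar\Delta_s(z)=\operatorname E\{\Delta_s(O_{s+1})\mid\mathcal F_s,Z_{s+1}=z\},\qquad g_{s+1}=\Delta_s(O_{s+1})-\bar\Delta_s(Z_{s+1}).
$$

Then $\operatorname E\{g_{s+1}\mid\mathcal F_s,Z_{s+1}\}=0$. Given $\mathcal F_s$, the randomized pair $Z'$ is independent of $T$. Hence $\operatorname E\langle T-M_s,\bar\Delta_s(Z')\rangle=0$, and

$$
G_s=\operatorname E\langle T-M_s,\ \Delta_s(O')-\bar\Delta_s(Z')\rangle .
$$

Given $\mathcal F_s$ and $(P,e,T)$, the law of $O'$ has density $1/\{Ke(a\mid x_i)\}$ with respect to the law of $O_{s+1}$, at label $i$ and assignment $a$. Put $V(i,a)=\kappa^2/e(a\mid x_i)$. Changing measure gives

$$
G_s=\frac1{K\kappa^2}\operatorname E\langle T-M_s,V(Z_{s+1})g_{s+1}\rangle,\qquad \operatorname E\|g_{s+1}\|^2\le\operatorname E\|\Delta_s(O_{s+1})\|^2\le KG_s .
$$

The map $e\mapsto\kappa^2/e$ is bounded by one and 1-Lipschitz on $[\kappa,1]$. The finitely many possible values of $V$ thus satisfy the covering condition of Lemma A.2. Apply part (b) of that lemma to the filtration starting at $\mathcal F_{s_0}$. With $G=\sum_{s=s_0}^{s_0+b-1}G_s$, it gives

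$$
G\le CJ_n\sqrt{G\,R(s_0,t)},\qquad\text{so}\qquad G\le CJ_n^2R(s_0,0).
$$

Summing over $t=0,\dots,m-1$ proves the lemma. ∎

### A.4 Completion of the Proofs

*Part (a).* We may assume $m\le n/2$, since otherwise the bound is trivial. Use the parameter $(P,e,T)\in\mathcal P\times\mathcal E\times\{0,1\}$ and the loss $|T-\psi|$.

Fix a finitely supported prior and condition on $X_1,\dots,X_n$. The conditional prior is again finitely supported. Let $\operatorname{err}(s,t)=\operatorname E\min\{M,1-M\}$ be the Bayes risk in experiment $(s,t)$, where $M$ is the posterior mean of $T$. It is nonincreasing in $s$ and $t$.

Lemma A.3, with $s_0=0$ and $b=n-m$, gives an $s$ such that $R(s,0)-R(s,m)\le CmJ_n^2/n$. This difference is the mean squared distance between the two nested posterior means. Since $\min\{x,1-x\}$ is 1-Lipschitz,

$$
\operatorname{err}(n,0)\le\operatorname{err}(s,0)\le\operatorname{err}(s,m)+CJ_n\sqrt{m/n}\le\operatorname{err}(0,m)+CJ_n\sqrt{m/n}.
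$$

Now average over the covariates. The left side becomes the Bayes risk of the observational study. The $m$ units in experiment $(0,m)$ form a trial of size $m$, so the average of $\operatorname{err}(0,m)$ is at most the average risk of $\varphi$.

By Lemma A.1, a single test $\psi$ satisfies

$$
\operatorname E^{\rm obs}_{P,e}|T-\psi|\le\operatorname E^{\rm trial}_P|T-\varphi|+CJ_n\sqrt{m/n}
$$

for all $(P,e,T)$. The cases $T=0$ and $T=1$ are the two required inequalities.

*Part (b).* Take $T=\theta(P)$, which lies in a finite-dimensional space under a finite prior. Condition on the covariates, and put $b=\lfloor(n-m)/L\rfloor$. If the constant in the hypothesis is large enough, then $b\ge n/(2L)$. Lemma A.3 and monotonicity give

$$
R(s_0+b,0)\le R(0,m)+\frac{CmJ_n^2}{b}R(s_0,0)\le R(0,m)+\tfrac12R(s_0,0)
$$

for $s_0=0,b,\dots,(L-1)b$. Since $R(0,0)\le1$, iteration yields $R(n,0)\le2R(0,m)+2^{-L}$. Average over the covariates and apply Lemma A.1 with squared loss on the unit ball. ∎

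## Appendix B. Proof of Proposition 3.2

### B.1 Large Classes Contain Large Cubes

Fix $n\ge2$. A *$(k,\delta)$-cube* consists of $k\le n$ distinct points $x_i$ and numbers $\alpha_i,\beta_i\in[\kappa,1-\kappa]$ with $\beta_i-\alpha_i\ge\delta$, subject to the following condition. For every choice of $\eta_i\in\{\alpha_i,\beta_i\}$, some $e\in\mathcal E$ satisfies $\max_i|e(x_i)-\eta_i|\le n^{-3}$. We allow $k=0$. Let $W_n$ be the supremum of $k\delta^2$ over all cubes.

**Lemma B.1.** *For each $u\in[n^{-1/2},1]$ there is a $(k,u/2)$-cube with $\log N_n(u)\le C(k+1)\log^2n$. Consequently,*

$$
J_n^2\le C(1+W_n)\log^4n.\tag{B.1}
$$

*Proof.* The counting follows Alon et al. (1997). On some list of $n$ points, $\mathcal E$ gives at least $N_n(u)$ vectors at pairwise distance greater than $u$. Round their coordinates down to the grid $\kappa+n^{-3}\mathbb Z$. The rounded vectors are at pairwise distance at least $u/2$.

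A *triple* $(i,\alpha,\beta)$ is a coordinate together with two grid values such that $\beta-\alpha\ge u/2$. There are at most $n^7$ triples. Put $\Gamma=3n^7$. A family $F$ of rounded vectors *shatters* a set of triples with distinct coordinates if it realizes every choice of one value from each triple.

We claim that $|F|\ge\Gamma^j$ implies that $F$ shatters at least $2^j$ sets. For $j=0$, take the empty set. For $j\ge1$, form at least $|F|/3$ disjoint pairs in $F$. Each pair determines a triple, so some triple $(i,\alpha,\beta)$ occurs at least $\Gamma^{j-1}$ times. By induction, the subfamilies with $i$th coordinate $\alpha$ and $\beta$ each shatter at least $2^{j-1}$ sets, none of which involves $i$. The family $F$ shatters all these sets. It also shatters each set common to both subfamilies after $(i,\alpha,\beta)$ is added. This gives at least $2^j$ sets.

If the largest shattered set has size $k$, at most $\Gamma^k$ sets are shattered. Hence $\lfloor\log N_n(u)/\log\Gamma\rfloor\log2\le k\log\Gamma$. The points of a shattered set are necessarily distinct, so they form the required cube.

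Finally, $k\le4W_n/u^2$. Therefore

$$
J_n\le1+C\log n\int_{n^{-1/2}}^1\sqrt{1+W_n/u^2}\,du\le C\sqrt{1+W_n}\,\log^2n .\qquad∎
$$

### B.2 The Hard Outcome Model

Let $C_1$ be a large constant. The constant in Proposition 3.2 is chosen after $C_1$.

**Case 1: $W_n\le C_1\log^4n$.** By (B.1), the hypothesis on $m$ implies $m\ge8000n$. Use one covariate value, $Y(0)=0$, and $Y(1)\in\{-1,1\}$ with mean $\pm1/(20\sqrt n)$. By Chebyshev's inequality, the trial rule errs with probability at most $800n/m\le0.1$. For any fixed $e$, Pinsker's inequality puts the two observational laws within total variation distance $0.07$. This proves (a) and (b).

**Case 2: $W_n>C_1\log^4n$.** Since $W_n\le n$, the sample size $n$ is large. Choose a $(k+1,\delta)$-cube with points $x_0,\dots,x_k$ and $k\delta^2\ge W_n/4$.

*Step 1: a signed measure.* Put $q=\lceil\log_4(100n)\rceil$, $B=4q^2$, and $\lambda=\kappa/(8B)$. Markov's inequality for polynomials states that $\max_{[0,B]}|f'|\le(2q^2/B)\max_{[0,B]}|f|$ when $f$ has degree at most $q$. Hence $\max_{[0,B]}|f|\le2\max_{[1,B]}|f|$.

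By the Hahn–Banach theorem, there is a signed measure $\nu=\nu_+-\nu_-$ on $[1,B]$, with total variation norm at most 2, such that

$$
\int d\nu=1,\qquad\int w^r\,d\nu(w)=0\quad(1\le r\le q).\tag{B.2}
$$

By Carathéodory's theorem, we may take $\nu_\pm$ finitely supported.

*Step 2: two priors.* For each cell $i=1,\dots,k$, define two measures on pairs $(w,\eta)$, with $[\alpha]$ denoting the unit mass at $\alpha$:

$$
\omega_{+}=\nu_+\otimes[\alpha_i]+\nu_-\otimes[\beta_i],\qquad \omega_{-}=\nu_-\otimes[\alpha_i]+\nu_+\otimes[\beta_i].
$$

Each has mass at most 2, and $\omega_+-\omega_-=\nu\otimes([\alpha_i]-[\beta_i])$.

Under the prior $\Pi_+$, the cells are independent. Cell $i$ receives sign $\sigma_i=\pm1$ and pair $(w_i,\eta_i)$ with probability $\omega_\pm(\{(w_i,\eta_i)\})/(4w_i)$. Its weight is then $p_i=w_i/\eta_i\le B/\kappa$. With the remaining probability the cell is empty, with $p_i=\sigma_i=0$ and $\eta_i=\alpha_i$. The prior $\Pi_-$ reverses all signs. Under both priors, cell 0 has $p_0=200n/\lambda$, $\sigma_0=0$, and $\eta_0=\alpha_0$.

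A draw defines $P$ by

$$
\Pr(X=x_i)=\lambda p_i/\Lambda,\qquad Y(0)=0,\qquad Y(1)=\sigma_i\text{ on }\{X=x_i\},
$$

where $\Lambda=\lambda\sum_{i=0}^kp_i\in[200n,201n]$. We pair it with some $e\in\mathcal E$ that is within $n^{-3}$ of $\eta_i$ at every $x_i$. The ATE equals $\lambda\sum_i\sigma_ip_i/\Lambda$.

Under $\Pi_+$, (B.2) gives

$$
\operatorname E\{\sigma_ip_i\}=\tfrac14(1/\alpha_i-1/\beta_i)\ge\delta/4,\qquad i=1,\dots,k .
$$

By Chebyshev's inequality, $\sum_i\sigma_ip_i\ge k\delta/8$ except with probability $64B^2/(\kappa^2k\delta^2)$. This is at most $0.01$ for large $C_1$. The reverse inequality, $\sum_i\sigma_ip_i\le-k\delta/8$, holds with the same probability under $\Pi_-$. Let $\mathcal P$ consist of the laws in the two supports with $|\sum_i\sigma_ip_i|\ge k\delta/8$.

*Step 3: the trial succeeds.* For $P\in\mathcal P$, the trial mean of $DY$ is half the ATE, so its absolute value is at least $c\lambda k\delta/n$. The second moment of $DY$ is at most $k/n$. By Chebyshev's inequality and (B.1), the error probability is at most

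$$
\frac{Cn}{m\lambda^2k\delta^2}\le\frac{Cn\log^4n}{mW_n}\le\frac{Cn\log^8n}{mJ_n^2}\le0.1 .
$$

*Step 4: the observational study fails.* Consider an auxiliary experiment in which cell $i$ contains a Poisson$(\lambda p_i)$ number of units, each treated with probability $\eta_i$. Under either prior, the cells produce independent data. Cell 0 has the same law under both.

Fix another cell and drop its index. A configuration without treated units does not reveal $\sigma$, so it has the same probability under both priors. A configuration with $j\ge1$ treated units of a given sign and $l$ controls has probabilities that differ by

$$
\pm\frac14\int \frac{\exp(-\lambda p)}{w}\,\frac{(\lambda w)^j\{\lambda(p-w)\}^l}{j!\,l!}\,d(\omega_+-\omega_-),\qquad p=w/\eta .
$$

Expand the exponential, and consider its term of order $h$. The integrand is then $w^{j+l+h-1}$ times a function of $\eta$.

- If $j+l+h=1$, the integrand is the constant $\lambda$, and the integral vanishes.
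- If $2\le j+l+h\le q+1$, the integral vanishes by (B.2).
- For each $r\ge q+2$, the absolute integrands with $j+l+h=r$ sum to at most $(2\lambda p)^r/r!\le4^{-r}$.

The total variation distance for one cell is therefore at most $4^{-q}$. For all cells together it is at most $k4^{-q}\le0.01$.

The total number of units is Poisson$(\Lambda)$, so it is at least $n$ with probability at least $0.99$. On that event, $n$ randomly selected units have law $Q^n_{P,\eta}$. This law is within $n^{-2}\le0.01$ of $Q^n_{P,e}$ in total variation.

A rule with error below $0.4$ throughout $\mathcal P\times\mathcal E$ would thus identify the prior in the auxiliary experiment with average error below $0.43$. The smallest possible average error is at least $0.495$. This contradiction proves (b). ∎

## Appendix C. Proof of Proposition 3.3

Constants here may also depend on $\mathcal E$ and on the exponents. By (1), the limit inferior in the proposition equals

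$$
b^*=\liminf_{n\to\infty}\frac{\log(n/J_n^2)}{\log n}\in[0,1].
$$

**Learning implies transfer.** Let $a\in(0,1/4]$ be attainable, and put $b=2a/(1-2a)$. For large $n$, take a $(k+1,\delta)$-cube with $k\ge1$ and $\delta\ge n^{-1/2}$. All other cubes contribute at most one to $W_n$.

Write $\delta_i=\beta_i-\alpha_i$. Put mass $\delta^2/(k\delta_i^2)$ on $x_i$ for $i\le k$, and the remaining mass on the last point. Choose one member of $\mathcal E$ for each vertex of the cube, holding the last coordinate fixed. Consider $N=\lfloor\kappa^2k/(2\delta^2)\rfloor\le n^2$ observations.

At the exact vertex values, changing coordinate $i$ gives a Kullback–Leibler divergence of at most $1/2$. The corresponding members of $\mathcal E$ therefore give laws within total variation distance $1/2+2/n$. They differ by at least $\delta_i/2$ at $x_i$. Summing the two-point bounds over coordinates, as in Assouad's lemma, shows that every estimator has risk at least $c\delta^2$ at some vertex.

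Attainability now gives $\delta^2\le C(k/\delta^2)^{-2a}$. This also holds trivially if $N=0$. Hence $k\delta^2\le Ck^{1-b}\le Cn^{1-b}$, so $W_n\le Cn^{1-b}$. By (B.1), $b^*\ge b$. Thus $b^*\ge2a^*/(1-2a^*)$.

**Transfer implies learning.** Let $0<b<b^*$, so that $J_k^2\le Ck^{1-b}$ for all $k$. Take $n\ge3$ and $u\in[n^{-1/2},1]$. A $(k,u/2)$-cube gives $2^k$ vectors on $k$ points at pairwise distance at least $u/4$. Hence $J_k^2\ge cku^2$, and $k\le Cu^{-2/b}$. Lemma B.1 yields

$$
\log N_n(u)\le Cu^{-2/b}\log^2n .
$$

To predict at $x$ from $n-1$ observations, choose a $[0,1]$-valued $u$-cover of $\mathcal E$ on the set $\{X_1,\dots,X_{n-1},x\}$. Let the choice depend only on this unordered set. Run exponential weights over the cover with squared loss and learning rate $1/2$. Output the average of the predictions at $x$ made after $t=0,\dots,n-1$ observations.

This algorithm has cumulative regret at most twice the logarithm of the size of the cover (Cesa-Bianchi and Lugosi, 2006, Section 3.3). Let $x=X_n$ be a fresh draw, and condition on $X_1,\dots,X_n$. The regret bound shows that the expected squared errors for $e(X_{t+1})$ after $t$ observations sum to at most $2\log N_n(u)+nu^2$. By exchangeability, the unconditional error after $t$ observations is the same at $X_n$ as at $X_{t+1}$. By convexity, the risk of the average is at most

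$$
u^2+2\log N_n(u)/n .
$$

With $u=n^{-b/(2+2b)}$, this is $O(n^{-b/(1+b)}\log^2n)$. Hence $a^*\ge b^*/(2+2b^*)$, which is the reverse inequality. ∎

## Appendix D. Proof of Proposition 3.4

By discarding output, we may take $m=\lceil200\sqrt n\rceil$. Let $X$ be uniform on $\mathcal X=\{1,\dots,n^3\}$, with $Y(0)=0$ and $Y(1)=y(X)$ for an arbitrary map $y:\mathcal X\to\mathcal X$.

Put $\epsilon=n^{-1/4}$ and $H=\lceil\exp(2\sqrt n)\rceil$. The class consists of $e_0=1/2$ and $e_j=(1+\epsilon h_j)/2$, where $h_1,\dots,h_H$ are sign functions chosen below. Then $J_n\le1+(\epsilon/2)\sqrt{1+\log(H+1)}\le3$.

*Choice of signs.* Call $(z,S)$ *admissible* if $z=(x_i,d_i)_{i\le n}$ has distinct $x_i$, and $S\subseteq\{x_i:d_i=1\}$ has at least $m/3$ elements. Define

$$
\ell_z(h)=\prod_{i\le n}\{1+\epsilon(2d_i-1)h(x_i)\},\qquad \mathcal B_S=\Big\{h:\sum_{x\in S}h(x)\ge\epsilon|S|/2\Big\}.
$$

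For a uniformly random sign function $h$, the factor $\ell_z$ is a density under which the $h(x)$, $x\in S$, are independent with mean $\epsilon$. Chebyshev's inequality gives $\operatorname E\{\ell_z1_{\mathcal B_S}\}\ge1-12/(m\epsilon^2)\ge0.94$. Also, $\operatorname E\ell_z^2\le\exp(\sqrt n)$.

An average of $H$ iid copies of a nonnegative variable $U$ falls more than $t$ below its mean with probability at most $\exp\{-Ht^2/(2\operatorname EU^2)\}$. There are at most $(3n^3)^n$ admissible pairs. By a union bound, independent random $h_j$ satisfy, with probability tending to one,

$$
\frac1H\sum_{j=1}^H\ell_z(h_j)\,1\{h_j\in\mathcal B_S\}\ge0.9\quad\text{for all admissible }(z,S).\tag{D.1}
$$

By Hoeffding's inequality, with probability tending to one they also satisfy $|\operatorname Eh_j(X)|\le1/n$ for every $j$. Fix such functions.

*The contradiction.* Suppose a transformation has total variation error below $1/4$ for all $(y,e)$. Draw $y$ uniformly at random. Let $z$ be the observed covariates and treatments, and let $S$ be the set of treated covariate values in the output.

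In a true trial, with probability $1-o(1)$, there are at least $m/3$ distinct treated covariate values, and every treated outcome equals $y(X)$. The transformation can guess $y(x)$ at a value not observed among the treated only with probability $n^{-3}$. The observed covariates are distinct with probability $1-o(1)$. Under $e_0$, the pair $(z,S)$ is therefore admissible with probability at least $3/4-o(1)$.

Since $\ell_z(h_j)$ is the likelihood ratio of $e_j$ to $e_0$, (D.1) gives

$$
\frac1H\sum_{j=1}^H{\Pr}_{e_j}\big(|S|\ge m/3,\ h_j\in\mathcal B_S\big)\ge0.9\,\{3/4-o(1)\}>0.6 .
$$

In a true trial the treated covariates are uniform, so Chebyshev's inequality bounds the probability of each of these events by $0.06+o(1)$. For the transformed data, each probability is thus at most $0.31+o(1)$. This is a contradiction. ∎
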